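# Milnor's conjecture on quadratic forms and the Nesterenko–Suslin theorem for arbitrary local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Milnor's conjecture on quadratic forms for every local ring in which 2 is invertible, and the Bloch–Kato conjecture for every local ring in which the modulus is invertible. The ring need not be regular or contain a field. Both results follow from an integral theorem conjectured by Bouis: the improved Milnor K-theory of any local ring is its motivic cohomology in bidegree $(n,n)$. In residue characteristic 2 we prove Milnor's conjecture for unramified regular local rings and discrete valuation rings with infinite residue field, and show that it can fail for singular rings.

## 1. Introduction

For a commutative ring $R$, let $K_*(R)$ be its Milnor K-theory: the tensor algebra on $R^\times$ modulo $\{a,1-a\}$ and $\{a,-a\}$. The second relation is redundant for semilocal rings with infinite residue fields [K1, §2]. For a local ring $A$, let $\widehat K_n(A)$ be Kerz's improved Milnor K-group. It equals $K_n(A)$ when the residue field is infinite.

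Let $W(A)$ be the Witt ring of symmetric bilinear forms and $I(A)$ its fundamental ideal. Milnor [Mi] asked whether, for fields, the maps
$$
\sigma_n\colon K_n(A)/2\to I^n(A)/I^{n+1}(A),\qquad h_n\colon K_n(A)/2\to H^n_{\text{ét}}(A,\mathbb Z/2)
$$
are bijective. Here $\sigma_n\{a_1,\dots,a_n\}=\prod_i\langle 1,-a_i\rangle$, and $h_n$ requires $1/2\in A$.

### Known results

For fields, the answer is yes by Voevodsky [Vo], Orlov–Vishik–Voevodsky [OVV] and, in characteristic 2, Kato [Kat]. Röndigs–Østvær [RØ] gave a proof for $\sigma_n$ using the slices of Witt theory, which also covers smooth semilocal rings over a field of characteristic zero.

Kerz proved the bijectivity of $h_n$ for semilocal rings, and of $\sigma_n$ for local domains, containing an infinite field of characteristic $\neq2$ [K1, §7]. Elmanto–Morrow proved $\widehat K_n(A)\cong H^n_{\rm mot}(A,\mathbb Z(n))$ for local rings containing a field [EM, Theorem 7.12].

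For local rings not containing a field, the best results known to me are the following.

* Jacobson [Ja] proved that $\prod\langle1,-a_i\rangle\mapsto(a_1)\cup\dots\cup(a_n)$ defines an isomorphism $I^n(A)/I^{n+1}(A)\cong H^n_{\text{ét}}(A,\mathbb Z/2)$ when $1/2\in A$. This does not give the injectivity of $\sigma_n$ or $h_n$.
* Bouis [B2, Theorem 2.21], using Lüders–Morrow [LM], proved the comparison with motivic cohomology for *henselian* local rings and *finite* coefficients. She conjectured the general case and noted that it is open even for smooth rings.
* For a discrete valuation ring $O$, the injectivity of $K_n(O)\to K_n(\operatorname{Frac}O)$ is due to Dennis–Stein [DS] for $n=2$ and to Suslin–Yarosh [SY] for $n=3$. Lüders [Lü] reduces the smooth case to that of discrete valuation rings, and records the result modulo integers prime to $(n-1)!$.

In particular, to my knowledge the injectivity of $\sigma_n$ was open for $n\ge4$, even for discrete valuation rings of mixed characteristic.

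### New results

**Theorem A.** *For every local ring $A$ and every $n\geq 0$, the symbol map*
$$\widehat K_n(A)\to H^n_{\rm mot}(A,\mathbb Z(n))$$
*is an isomorphism.*

**Theorem B.** *Let $A$ be a local ring.*

1. *If $m\in A^\times$, the Galois symbol $\widehat K_n(A)/m\to H^n_{\text{ét}}(A,\mu_m^{\otimes n})$ is an isomorphism.*
2. *If $2\in A^\times$, then $\sigma_n$ induces an isomorphism $\widehat K_n(A)/2\cong I^n(A)/I^{n+1}(A)$.*

**Theorem C.**

1. *Let $A$ be local and essentially smooth over a field or a Dedekind domain. Then $\widehat K_n(A)/m\to K_n(\operatorname{Frac}A)/m$ is injective for all $n\ge 0$ and $m\geq1$.*
2. *Let $A$ be a local ring with infinite residue field that is a filtered colimit of rings as in (1). Then $\sigma_n$ is bijective, even if $2\notin A^\times$. This covers discrete valuation rings and unramified regular local rings with infinite residue field.*
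3. *If $\operatorname{char}k=2$ and $A=k[x,y,z]/(x,y,z)^2$, then $\sigma_3$ is not injective.*

The field cases are inputs to the proof, as is Bouis's theory [B1, B2, BK]. We do not prove the integral Gersten conjecture for discrete valuation rings.

### Method

A descent statement (§3) reduces Theorem A to localizations of $\mathbb Z[x_1,\dots,x_d]$. A reciprocity law with modulus (§4) then reduces it to discrete valuation rings $O$ (§5). The main step (§6) deduces injectivity for $O$ in degree $n$ from the theorem in degree $n-1$ for the singular local rings $O\times_kO$ and $O\times_kO\times_kO$. The induction therefore has to include singular rings.

These fibre products come from the work of Stein, Keune and Loday on relative $K_2$. Henselian surjections were used in this context by Hoobler [Ho], and closed Mayer–Vietoris sequences by Kahn [Kah]. Section 4 rests on Kerz's version of Milnor's exact sequence.

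## 2. Results used

Write $H^{j,n}(-;\Lambda)=H^j_{\rm mot}(-,\Lambda(n))$, omit $\Lambda=\mathbb Z$, and denote symbol maps by $s$. The letter $\ell$ denotes a prime.

**(I1) Fields.** For a field $L$, we have $K_n(L)\cong H^{n,n}(L)$ [NS, To]. If $\ell\ne\operatorname{char}L$, then $H^{j,n}(L;\mathbb Z/\ell)=H^j_{\text{ét}}(L,\mu_\ell^{\otimes n})$ for $j\le n$ [Vo]. If $\ell=\operatorname{char}L$, then $H^{j,n}(L;\mathbb Z/\ell)=0$ for $j\ne n$ [GL].

**(I2) Improved Milnor K-theory** [K2, Proposition 10, Theorem 13]. For a local ring $(A,\mathfrak m)$ put $A(t)=A[t]_{\mathfrak mA[t]}$. Then $\widehat K_n(A)$ is the equalizer of $K_n(A(t))\rightrightarrows K_n(A(t_1,t_2))$. The map $K_n(A)\to\widehat K_n(A)$ is surjective. It is bijective if the residue field has more than $M_n$ elements, where $M_n$ depends only on $n$.

**(I3) Motivic cohomology of general rings.** The complexes $\mathbb Z(n)$ are Nisnevich sheaves and commute with filtered colimits of rings. The $\mathbb Z(n)[2n]$ are the graded pieces of a multiplicative filtration on algebraic K-theory $K^Q$. This filtration is complete on finite-dimensional noetherian schemes and is rationally split by the Adams eigenspaces. If $m$ is invertible, then $H^{j,n}(-;\mathbb Z/m)=H^j_{\text{ét}}(-,\mu_m^{\otimes n})$ for $j\le n$. See [B1, Theorems C, D].

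For a local ring $A$, the following hold [B2, Corollaries 2.10, 2.12 and §2.2].

* (a) $\tau^{\le n}\mathbb Z(n)(A)$ is the value at $A$ of the left Kan extension of the classical motivic complex from smooth $\mathbb Z$-algebras.
* (b) $H^{n+1,n}(A)=0$ for $n\ge1$. Hence $H^{n,n}(A;\mathbb Z/m)=H^{n,n}(A)/m$.
* (c) $s$ factors through $\widehat K_n(A)$, and is bijective for $n\le1$.

**(I4) The classical theory.** Let $E^{j,n}$ be the cohomology theory represented by Spitzweck's oriented motivic ring spectrum [Sp]. It is $\mathbb A^1$-invariant, commutes with filtered colimits, and has symbol maps $s\colon K_n(R)\to E^{n,n}(R)$. On localizations of smooth algebras over fields or Dedekind domains, $E$ and $H$ agree multiplicatively and are computed by Bloch's cycle complexes [Sp, EM, BK, BEM]. In particular they have localization sequences there [Ge].

The theory $E$ has Gysin maps for projective local complete intersection morphisms [DJK]. Thus a monic $q\in R[t]$ gives a transfer
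$$\operatorname{Tr}_q\colon E^{j,n}(R[t]/q;\Lambda)\to E^{j,n}(R;\Lambda).$$
It commutes with base change and is additive over comaximal factorizations of $q$. Moreover $\operatorname{Tr}_q\circ\operatorname{res}=\deg q$.

**(I5) Semilocal principal ideal domains.** Let $O$ be such a ring, with fraction field $F$ and infinite residue fields $k_i$. Then
$$K_n(O)\to K_n(F)\to\bigoplus_iK_{n-1}(k_i)\to0\tag{1}$$
is exact, and the first map is injective for $n=2$.

For $n=2$ this is classical: use Quillen's localization sequence and $K_2=K_2^Q$ [DS, NS]. For general $n$, choose prime elements $\varpi_i$ with $\varpi_i\equiv1\bmod\varpi_j$ for $j\neq i$. By the case $n=2$, the symbols $\{\varpi_i,\varpi_j\}$ for $i\ne j$ come from $K_2(O)$, as do the symbols $\{\varpi_i,u\}$ for units $u\equiv1\bmod\varpi_i$. So every class has the form $y_0+\sum\{\varpi_i\}y_i$ with $y_0,y_i\in K_*(O)$. Its residues vanish only if each $y_i$ lies in the ideal generated by such units $u$, and then the class comes from $K_n(O)$. Surjectivity follows by lifting units.

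Comparing (1) with the localization sequence gives $K_2(O)\cong H^{2,2}(O)$.

## 3. Descent along a surjection

Let $R\to A=R/J$ be a surjection of noetherian local rings. Put
$$Q_i=R\times_A\dots\times_AR\qquad(i+1\text{ factors}).$$
These are local rings, finite over $R=Q_0$, and they form a simplicial ring. After applying a functor to abelian groups, the projections give differentials $\delta=p_0-p_1$ from $Q_1$ to $R$, and $\delta=p_{01}+p_{12}-p_{02}$ from $Q_2$ to $Q_1$.

**Proposition 3.1.** *Let $n\ge1$, let $\Lambda$ be $\mathbb Z$ or $\mathbb Z/\ell$, and put $h=H^{n,n}(-;\Lambda)$.*

1. *The sequence $h(Q_1)\to h(R)\to h(A)\to0$ is exact.*
2. *If $H^{n-1,n}(R;\Lambda)\to H^{n-1,n}(A;\Lambda)$ is surjective, then $h(Q_2)\to h(Q_1)\to h(R)$ is exact.*

*Proof.* Put $T=\tau^{\le n}\mathbb Z(n)$. We claim that $|T(Q_\bullet)|\to T(A)$ is an equivalence.

Let $R^h$ be the henselization of $R$ along $J$. By flatness,
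$$Q_i^h:=Q_i\otimes_RR^h=R^h\times_A\dots\times_AR^h.$$
For a smooth $\mathbb Z$-algebra $S$, the map $\operatorname{Hom}(S,R^h)\to\operatorname{Hom}(S,A)$ is surjective [El]. Its Čech nerve is $\operatorname{Hom}(S,Q^h_\bullet)$, which therefore has realization $\operatorname{Hom}(S,A)$. By (I3a), for local $B$ the complex $T(B)$ is the colimit of the classical motivic complexes of the $S$, weighted by $\operatorname{Hom}(S,B)$. Hence $|T(Q^h_\bullet)|\simeq T(A)$.

Let $C_i$ be the cofibre of $\mathbb Z(n)(Q_i)\to\mathbb Z(n)(Q_i^h)$. Over $U=\operatorname{Spec}R\setminus V(J)$, the scheme $\operatorname{Spec}Q_i$ is a disjoint union of $i+1$ copies of $U$. Nisnevich excision and continuity show that the projections induce $C_i\simeq C_0^{\,i+1}$.

Since $H^{n+1,n}(Q_i)=0$, the cofibre of $T(Q_i)\to T(Q_i^h)$ is $\tau^{\le n}C_i\simeq(\tau^{\le n}C_0)^{i+1}$. This simplicial object is the Čech nerve of $\tau^{\le n}C_0\to0$, so its realization is zero. This proves the claim.

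By (I3b), $T\otimes^L\Lambda$ computes $H^{j,n}(-;\Lambda)$ for $j\le n$ on local rings. We obtain a first-quadrant spectral sequence
$$\pi_iH^{n-j,n}(Q_\bullet;\Lambda)\Rightarrow H^{n-i-j,n}(A;\Lambda).$$
It gives $\pi_0h(Q_\bullet)=h(A)$ and an exact sequence
$$H^{n-1,n}(R;\Lambda)\to H^{n-1,n}(A;\Lambda)\to\pi_1h(Q_\bullet)\to0.\qquad\square$$

## 4. Reciprocity with modulus

In this section $A$ is a noetherian factorial local ring with infinite residue field $k$, and $n\geq 1$. A bar denotes reduction to $k$. Call a polynomial in $A[t]$ *unitary* if its leading coefficient is a unit. A unitary polynomial is comaximal with another polynomial exactly when their reductions are coprime.

### Residues and norms

For a finite set $\mathcal S$ of monic irreducible polynomials, let $\Gamma_{\mathcal S}$ be the multiplicative group generated by $A^\times$ and $\mathcal S$. Let $K_*(\Gamma_{\mathcal S})$ be its tensor algebra modulo $\{x,-x\}$, and modulo $\{x,1-x\}$ whenever both entries lie in $\Gamma_{\mathcal S}$. This ring is graded commutative.

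We use Serre's construction of residues [Mi, §2]. For a ring $B$, let
$$K_*(B)[\xi]=K_*(B)\oplus\xi K_*(B)$$
be the graded commutative ring with $\deg\xi=1$ and $\xi^2=\xi\{-1\}$. Suppose $\pi\in\mathcal S$ is comaximal with the other members of $\mathcal S$. As for fields, $\pi^iu\mapsto i\xi+\{u\bmod\pi\}$ defines a ring map $K_*(\Gamma_{\mathcal S})\to K_*(A[t]/\pi)[\xi]$. The coefficient of $\xi$ is the residue $\partial_\pi$. Using the parameter $1/t$ and leading coefficients gives in the same way $\partial_\infty$, with values in $K_*(A)$.

Call a tuple of quotients of unitary polynomials *feasible* if irreducible factors of different entries are always associate or comaximal. Kerz defines a group $K^t_{n+1}(A)$ from the feasible $(n+1)$-tuples by imposing multilinearity and the two relations above. It is generated by feasible tuples whose entries are units or irreducible polynomials. He proves [K1, §4] that
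$$0\to K_{n+1}(A)\to K^t_{n+1}(A)\xrightarrow{(\partial_\pi)}\bigoplus_\pi K_n(A[t]/\pi)\to0\tag{2}$$
is exact, where $\pi$ runs over all monic irreducible polynomials.

Since $\partial_\infty$ kills $K_{n+1}(A)$, there are unique maps $N_\pi\colon K_n(A[t]/\pi)\to K_n(A)$ such that
$$\partial_\infty+\sum_\pi N_\pi\partial_\pi=0\tag{3}$$
on $K^t_{n+1}(A)$. In particular, (3) holds on $K_{n+1}(\Gamma_{\mathcal S})$ if the members of $\mathcal S$ are pairwise comaximal. Applying it to $\{t,a_1,\dots,a_n\}$ shows that $N_t=\mathrm{id}$.

**Lemma 4.1.** *We have $sN_\pi=\operatorname{Tr}_\pi s$ as maps $K_n(A[t]/\pi)\to E^{n,n}(A)$.*

*Proof.* A generator $\theta$ of $K^t_{n+1}(A)$ has entries in some $\Gamma_{\mathcal S}$ with $\mathcal S$ pairwise comaximal. It defines a class $s\theta$ on the complement in $\mathbb P^1_A$ of the disjoint divisors $\infty$ and $V(\pi)$, $\pi\in\mathcal S$.

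Near $V(\pi)$ write $\theta=\{\pi\}\theta_1+\theta_2$, where the $\theta_i$ involve only units along $V(\pi)$. This shows that the boundary of $s\theta$ along $V(\pi)$ is the Gysin image of $s\partial_\pi\theta$. The same holds at $\infty$. The sum of these boundaries vanishes in $E^{n+2,n+1}(\mathbb P^1_A)$. Pushing forward to $A$ gives
$$s\partial_\infty\theta+\sum_\pi\operatorname{Tr}_\pi s\partial_\pi\theta=0.$$
Compare this with (3), and use the surjectivity in (2). $\square$

### The modulus condition

We need reciprocity for tuples that are not feasible, such as $(t,t-p)$ in residue characteristic $p$. We use the following elementary fact.

> $(*)$ Let $\varphi\in k(t)$ have nonzero derivative, and let $Z$ be a finite subset of an algebraic closure of $k$. For all but finitely many $c\in k$, the numerator of $\varphi+c$ is separable and has no root in $Z$.

Fix a unitary polynomial $f$, and let $\mathcal F$ be its set of monic irreducible factors. These need not be comaximal with each other. Call $\mathcal S$ *admissible* if its members are pairwise comaximal and comaximal with $f$. For such $\mathcal S$ put
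$$\rho=\partial_\infty+\sum_{\pi\in\mathcal S}N_\pi\partial_\pi\colon K_{n+1}(\Gamma_{\mathcal S\cup\mathcal F})\to K_n(A).$$
This is compatible with enlarging $\mathcal S$. For $h\in\Gamma_{\mathcal S}$, write $h=w/v$ with $v,w$ comaximal unitary polynomials. We say that $h\equiv1\bmod f_1$ if $f_1$ divides $v-w$.

**Lemma 4.2.** *Let $\mathcal S$ be admissible and let $u_1,\dots,u_{n-r},h\in\Gamma_{\mathcal S}$. Let $f_1,\dots,f_r\in\Gamma_{\mathcal F}$ be polynomials with $f_r\mid\dots\mid f_1$. If $r>0$, assume $h\equiv1\bmod f_1$. Then*
$$\rho\{u_1,\dots,u_{n-r},h,f_1,\dots,f_r\}=0.$$

*Proof.* We use induction on $r$, for all $\mathcal S$ at once. If $r=0$ or $f_1$ is constant, apply (3). The case $h=1$ is trivial.

Otherwise write $h=w/v$ as above and $v-w=f_1u$. Then $\bar u\ne0$. Indeed, if $\bar v=\bar w$, then $v,w$ are constant by comaximality, and $f_1\mid v-w$ forces $h=1$. Also $\bar u$ and $\bar v$ are coprime.

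Choose $M>\deg u$ that is nonzero in $k$. For $c\in A$ put
$$a=t^M+c,\qquad b=1-f_1a,\qquad e=u-va.$$
These polynomials are unitary. Up to scalars, their reductions are the numerators of $\varphi+\bar c$ for
$$\varphi=t^M,\qquad t^M-1/\bar f_1,\qquad t^M-\bar u/\bar v.$$
Each $\varphi$ has a pole of order $M$ at infinity, and so has nonzero derivative. By $(*)$ we can choose $c$ so that $\bar a,\bar b,\bar e$ are separable and coprime to $\bar u\bar f\prod_{\pi\in\mathcal S}\bar\pi$. The identities
$$b+f_1a=1,\qquad e+va=u,\qquad vb-f_1e=w$$
show that they are also pairwise coprime. Thus $\mathcal S$ remains admissible when we add the monic irreducible factors of $abe$.

Now $h=h'h''$ with $h'=b$ and $h''=w/(vb)$. We have
$$1-h'=f_1a,\qquad 1-h''=f_1e/(vb).$$
The Steinberg relation gives
$$\{h,f_1\}=\{a,h'\}+\{e/(vb),h''\}.$$
Both $h'$ and $h''$ are $\equiv1\bmod f_1$, hence modulo $f_2$ if $r>1$. Our symbol is therefore a sum of two symbols to which the induction hypothesis applies. $\square$

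**Proposition 4.3.** *Let $f,g\in A[t]$ be unitary, with $f(0)\in A^\times$. There are finitely many monic irreducible polynomials $\pi$, each comaximal with $fg$, and signs $\epsilon_\pi$, such that*
$$\alpha|_{t=0}=\sum_\pi\epsilon_\pi N_\pi(\alpha|_\pi),\qquad z|_{t=0}=\sum_\pi\epsilon_\pi\operatorname{Tr}_\pi(z|_\pi)$$
*for all $\alpha\in K_n(A[t,1/f])\otimes\Lambda$ and $z\in E^{n,n}(A[t,1/f];\Lambda)$. Here $|_\pi$ denotes restriction to $A[t]/\pi$.*

*Proof.* Choose $q_0=t\prod_i(t-a_i)$ of degree greater than $n\deg f$, where the $\bar a_i$ are distinct, nonzero, and not roots of $\bar f\bar g$. The function $\bar q_0/\bar f^n$ has a simple zero, so its derivative is nonzero. By $(*)$ there is $c\in A$ such that the monic polynomial $q_1=q_0-cf^n$ has separable reduction coprime to $\bar q_0\bar f\bar g$.

The set $\mathcal S$ of monic irreducible factors of $q_0q_1$ is admissible, and $h=q_0/q_1\equiv1\bmod f^n$.

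The group $K_n(A[t,1/f])$ is generated by symbols $\alpha=\{g_1,\dots,g_n\}$ with $g_i\mid f$. Put $f_n=g_n$ and $f_i=-g_if_{i+1}$ for $i<n$. The relation $\{-x,x\}=0$ gives $\alpha=\{f_1,\dots,f_n\}$, and $f_n\mid\dots\mid f_1\mid f^n$. By Lemma 4.2, $\rho\{h,f_1,\dots,f_n\}=0$. Since $h(\infty)=1$, this says
$$\sum_{\pi\mid q_0}N_\pi(\alpha|_\pi)=\sum_{\pi\mid q_1}N_\pi(\alpha|_\pi).$$
Isolating the term $\pi=t$ gives the first formula.

For the second, note that $f$ is invertible in $A[\lambda][t]/(q_0-\lambda cf^n)$. Pull $z$ back to this ring and transfer it to $A[\lambda]$. By $\mathbb A^1$-invariance, the values at $\lambda=0$ and $\lambda=1$ agree. This gives $\operatorname{Tr}_{q_0}(z|_{q_0})=\operatorname{Tr}_{q_1}(z|_{q_1})$, which is the second formula. $\square$

## 5. Reduction to discrete valuation rings

Let $\mathcal L$ be the class of local rings essentially of finite type over $\mathbb Z$ with infinite residue field. For a prime $p$ and $d\ge1$, it contains the discrete valuation ring
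$$O_{p,d}=\mathbb Z[x_1,\dots,x_d]_{(p)}.$$

**Proposition 5.1.** *Fix $n\geq1$ and $\Lambda=\mathbb Z$ or $\mathbb Z/\ell$. If $s\colon K_n(-)\otimes\Lambda\to H^{n,n}(-;\Lambda)$ is surjective (respectively bijective) for all $O_{p,d}$, then it is surjective (respectively bijective) for all rings in $\mathcal L$.*

*Proof.* First let $P=\mathbb Z[x_1,\dots,x_d]_{\mathfrak p}\in\mathcal L$, with residue characteristic $p\geq 0$. Put $O=\mathbb Z[x]_{(p)}$. If $p=0$, then $O$ is a field and (I1) replaces the hypothesis. On $P$ and $O$ we identify $H$ with $E$.

Let $F,G\in\mathbb Z_{(p)}[x]$, with $F$ a unit in $P$ and $G\not\equiv0\bmod p$. Let $y\in P^d$ be the tautological point. Since the residue field is infinite, there is $v\in P^d$ with $F(y+v)G(y+v)\in P^\times$. For $M\ge\deg F,\deg G$ put
$$f=(1+t)^{M+1}F\Big(y+\frac{tv}{1+t}\Big),\qquad g=(1+t)^MG\Big(y+\frac{tv}{1+t}\Big).$$
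These polynomials are unitary, and $f(0)=F(y)$ is a unit. The substitution $x\mapsto y+tv/(1+t)$ defines
$$\phi\colon\mathbb Z_{(p)}[x,1/F]\to P[t,1/f].$$
At $t=0$ this is the canonical map to $P$. For each $\pi$ of Proposition 4.3, the induced map to $P[t]/\pi$ inverts $G$.

Let $z\in E^{n,n}(P;\Lambda)$. It comes from some $\mathbb Z_{(p)}[x,1/F]$. If $s$ is surjective for $O$, this class becomes a sum of symbols after inverting a suitable $G$. Apply Proposition 4.3 to its image under $\phi$. Then $z$ is a sum of transfers of symbols, so it lies in the image of $s$ by Lemma 4.1.

Let $\alpha\in K_n(P)\otimes\Lambda$ with $s\alpha=0$. If $s$ is injective for $O$, then $\alpha$ comes from a class over some $\mathbb Z_{(p)}[x,1/F]$ that vanishes after inverting a suitable $G$. Proposition 4.3 gives $\alpha=0$. This settles the case of $P$.

A general $A\in\mathcal L$ is a quotient of such a $P$. Surjectivity for $A$ follows from Proposition 3.1(1).

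For injectivity, lift an element of $\ker s$ to $\tilde\alpha\in K_n(P)\otimes\Lambda$. By Proposition 3.1(1), $s\tilde\alpha=\delta z$ for a class $z$ over $Q_1=P\times_AP$. Since $Q_1\in\mathcal L$, we have $z=s\beta$ for some $\beta$. Injectivity for $P$ gives $\tilde\alpha=\delta\beta$, which maps to zero over $A$. $\square$

## 6. Finite coefficients

Let $O$ be a discrete valuation ring with uniformizer $\varpi$, fraction field $F$ and infinite residue field $k$. Let $Q_\bullet$ be the simplicial ring attached to $O\to k$, and put $U=1+\varpi O$.

For $u\in U$, the symbol $\{\varpi,u\}$ has trivial residue. By (I5) it defines a homomorphism
$$D\colon U\to K_2(O)\subset K_2(F),\qquad D(u)=\{\varpi,u\}.$$
If $u=1-\varpi x$ with $x\in O^\times$, then $D(u)=\{u,x\}$.

**Lemma 6.1.** *For $u,v\in U$, we have $D(u)\{v\}+D(v)\{u\}=0$ in $K_3(O)$.*

*Proof.* The expression is bimultiplicative. Every element of $U$ is a product of two elements $1-\varpi y$ with $\bar y$ outside any prescribed finite subset of $k$. So we may assume $u=1-\varpi x$ and $v=1-\varpi y$, where $x,y,x-y$ are units.

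Put $z=y/x$. The expression is $\{u,x,v\}+\{v,y,u\}=\{z,u,v\}$. Since $v-zu=1-z$, we have
$$\Big\{\frac v{1-z},\frac{-zu}{1-z}\Big\}=0.$$
Multiply by $\{z\}$ and use $\{z,1-z\}=\{z,-z\}=0$. This gives $\{z,v,u\}=0$. $\square$

A unit of $Q_1$ is a pair $(a,b)$ of units of $O$ with $a/b\in U$. Define $\mu\colon(Q_1^\times)^{\otimes r}\to K_{r+1}(O)$ by
$$\mu\big((a_1,b_1)\otimes\dots\otimes(a_r,b_r)\big)=\sum_i(-1)^{i-1}D(a_i/b_i)\{b_1,\dots,b_{i-1},a_{i+1},\dots,a_r\}.$$
The image of $\mu(y)$ in $K_{r+1}(F)$ is $\{\varpi\}\,\delta y$. The point of the next lemma is that its identities hold already over $O$.

**Lemma 6.2.** *The map $\mu$ descends to $\mu\colon K_r(Q_1)\to K_{r+1}(O)$, and $\mu\delta=0$ on $K_r(Q_2)$.*

*Proof.* On tensors we have the product rule
$$\mu(xy)=\mu(x)\,p_0(y)+(-1)^{\deg x}p_1(x)\,\mu(y).\tag{4}$$
The difference $p_0y-p_1y$ is given by the sum defining $\mu(y)$, with $\{a_i/b_i\}$ in place of $D(a_i/b_i)$. Lemma 6.1 therefore gives
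$$D(u)(p_0y-p_1y)+\{u\}\mu(y)=0\qquad(u\in U).\tag{5}$$

We first show that $\Delta=\mu p_{01}+\mu p_{12}-\mu p_{02}$ vanishes on tensors of units of $Q_2$. For $x=(a,b,c)\in Q_2^\times$ and a tensor $y$, formula (4) gives
$$\Delta(xy)=-D(b/c)(p_0y-p_1y)-\{b/c\}\mu(p_{01}y)-\{c\}\Delta(y).$$
The first two terms cancel by (5). Hence $\Delta=0$ by induction on the degree.

By (4), it remains to show that $\mu$ kills each Steinberg tensor $(a,b)\otimes(1-a,1-b)$. Choose $c\equiv a\bmod\varpi$ such that $(a-c)/\varpi$ and $(c-b)/\varpi$ are units. Applying $\Delta=0$ to $(a,c,b)\otimes(1-a,1-c,1-b)$ reduces us to the case $a-b=\varpi w$ with $w\in O^\times$.

In that case put $u=a/b$ and $v=(1-a)/(1-b)$. Then $D(u)=\{u,-w/b\}$ and $D(v)=\{v,w/(1-b)\}$. The value of $\mu$ is
$$D(u)\{1-a\}-D(v)\{b\}=-\{-w/b,u,1-a\}-\{w/(1-b),b,v\}.$$
Now $\{-b,a/b,1-a\}=0$ and $\{1-b,b\}=0$. So this equals
$$-\{w\}\big(\{u,1-a\}+\{b,v\}\big)=-\{w\}\big(\{a,1-a\}-\{b,1-b\}\big)=0.\qquad\square$$

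**Proposition 6.3.** *Let $n\ge2$. If*
$$K_{n-1}(Q_2)/\ell\xrightarrow{\delta}K_{n-1}(Q_1)/\ell\xrightarrow{\delta}K_{n-1}(O)/\ell$$
*is exact, then $K_n(O)/\ell\to K_n(F)/\ell$ is injective.*

*Proof.* Put $\mathcal K=K_*(O)[\xi]$. For $x=\varpi^iw$ with $w\in O^\times$, write $[x]=i\xi+\{w\}$. Then $[x][-x]=0$. Sending $\xi$ to $\{\varpi\}$ identifies $K_*(F)$ with $\mathcal K/\mathcal J$, where the ideal $\mathcal J$ is generated by the elements $[x][1-x]$.

Define a homomorphism $r\colon U\to\mathcal K_2$ by $r(u)=\xi\{u\}-D(u)$. If $x=\varpi^iw$ with $i>0$, then $iD(1-x)+\{w,1-x\}=0$ in $K_2(O)\subset K_2(F)$. Hence $[x][1-x]=i\,r(1-x)$. Every other nonzero generator of $\mathcal J$ reduces to this case, up to sign, by replacing $x$ with $1-x$ or $x^{-1}$.

The elements $u=1-\varpi x$ with $x\in O^\times$ generate $U$. For these, $r(u)=[\varpi x]\{u\}$, so $(\xi+\{-x\})r(u)=0$. Thus $\sum_ur(u)K_*(O)$ is an ideal, and it contains $\mathcal J$. Moreover
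$$r(u)\{c_2,\dots,c_{n-1}\}=\xi\,\delta\beta-\mu\beta\quad\text{for}\quad\beta=\{(u,1),(c_2,c_2),\dots,(c_{n-1},c_{n-1})\}.$$
So every element of $\mathcal J_n$ has the form $\xi\,\delta\beta-\mu\beta$ with $\beta\in K_{n-1}(Q_1)$.

Suppose $\alpha\in K_n(O)$ vanishes in $K_n(F)/\ell$. Then $\alpha=\xi\,\delta\beta-\mu\beta$ in $\mathcal K_n/\ell$ for some $\beta$. Comparing components gives $\delta\beta=0$ and $\alpha=-\mu\beta$ modulo $\ell$. By hypothesis $\beta=\delta\beta'$ modulo $\ell$. Lemma 6.2 gives $\alpha=0$ modulo $\ell$. $\square$

**Lemma 6.4.** *For $r\ge2$, the map $H^{r-1,r}(O;\mathbb Z/\ell)\to H^{r-1,r}(k;\mathbb Z/\ell)$ is surjective.*

*Proof.* If $\ell=\operatorname{char}k$, the target is zero. Otherwise both groups are étale cohomology groups.

Let $O'=O[t]/\Phi_\ell$, where $\Phi_\ell$ is the cyclotomic polynomial, and let $\zeta$ be the class of $t$. This algebra is finite étale of degree $\ell-1$, and $k'=O'\otimes_Ok$ is a product of fields. By (I1), and because $r-1\ge1$, the group $H^{r-1}_{\text{ét}}(k',\mu_\ell^{\otimes r})$ is generated by classes $\zeta\cup(u_1)\cup\dots\cup(u_{r-1})$ with $u_i\in k'^\times$. These lift to $O'$. The trace commutes with base change, and the trace from $k'$ to $k$ is surjective. $\square$

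**Proposition 6.5.** *For all $A\in\mathcal L$, all $n$ and all $\ell$, the map $K_n(A)/\ell\to H^{n,n}(A;\mathbb Z/\ell)$ is bijective.*

*Proof.* For $n\le2$, use (I3c), (I5) and Proposition 5.1. Let $n\ge3$ and $O=O_{p,d}$. With $\mathbb Z/\ell$-coefficients, the localization sequence reads
$$H^{n-1,n}(F)\xrightarrow{\partial}H^{n-2,n-1}(k)\to H^{n,n}(O)\to K_n(F)/\ell\to K_{n-1}(k)/\ell.$$
For a class $z$ over $O$ we have $\partial(\{\varpi\}z)=\bar z$. So the first map is surjective by Lemma 6.4. Together with (1), this shows that $s$ is surjective for $O$. By Proposition 5.1, $s$ is surjective on $\mathcal L$ in every degree.

We prove injectivity by induction on $n$. By Lemma 6.4 and Proposition 3.1(2), the complex
$$H^{n-1,n-1}(Q_2;\mathbb Z/\ell)\to H^{n-1,n-1}(Q_1;\mathbb Z/\ell)\to H^{n-1,n-1}(O;\mathbb Z/\ell)$$
is exact. All three rings belong to $\mathcal L$. By induction, this is the complex in Proposition 6.3. Hence $K_n(O)/\ell$ injects into $K_n(F)/\ell=H^{n,n}(F;\mathbb Z/\ell)$, and $s$ is injective for $O$. Proposition 5.1 completes the induction. $\square$

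## 7. Integral coefficients

In this section $O=O_{p,d}$, $n\ge3$, and $s\colon K_n(O)\to H^{n,n}(O)$ is the integral symbol map. We write $M[\ell]$ for the $\ell$-torsion of a group $M$.

**Lemma 7.1.** *The map $K_n(O)[\ell]\to H^{n,n}(O)[\ell]$ is surjective for every prime $\ell$.*

*Proof.* The ring $O'=O[t]/\Phi_\ell$ is a localization of $\mathbb Z[\zeta_\ell][x]$ and a semilocal principal ideal domain. Let $F'$ be its fraction field and $k_i$ its residue fields. Let $\tau\in E^{0,1}(O';\mathbb Z/\ell)$ be the class given by $\zeta_\ell$.

The residue map
$$H^{n-2,n}(F';\mathbb Z/\ell)\to\bigoplus_iH^{n-3,n-1}(k_i;\mathbb Z/\ell)$$
is surjective. Indeed, by (I1) its target is zero if $\ell=p$, and otherwise it is $\tau^2$ times the residue map of (1). Hence
$$E^{n-1,n}(O';\mathbb Z/\ell)\hookrightarrow H^{n-1,n}(F';\mathbb Z/\ell)=\tau\cdot K_{n-1}(F')/\ell.$$

We claim that the group on the left is generated by products
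$$w\cdot\{u_3,\dots,u_n\},\qquad w\in E^{1,2}(O';\mathbb Z/\ell),\quad u_j\in O'^\times.$$

* If $\ell\ne p$, each element is $\tau y$, where $y$ has trivial residues. By (1), $y$ comes from $K_{n-1}(O')$.
* If $\ell=p$, then $O'$ is a discrete valuation ring. So $K_{n-1}(F')$ is generated by symbols $\{a,u_3,\dots,u_n\}$ with $a\in F'^\times$. The class $\tau\{a\}$ extends to $O'$, because its residue lies in $H^{0,1}(k_1;\mathbb Z/p)=0$.

This proves the claim. The Bockstein maps $E^{n-1,n}(O';\mathbb Z/\ell)$ onto $E^{n,n}(O')[\ell]$. It sends $w$ into $E^{2,2}(O')[\ell]$, which is $K_2(O')[\ell]$ by (I5). Therefore $K_n(O')[\ell]\to E^{n,n}(O')[\ell]$ is surjective.

Let $z\in H^{n,n}(O)[\ell]$, and write $z|_{O'}=sy$ with $\ell y=0$. By Lemma 4.1,
$$-z=(\ell-1)z=\operatorname{Tr}_{\Phi_\ell}(sy)=s(N_{\Phi_\ell}y),$$
and $N_{\Phi_\ell}y$ is killed by $\ell$. $\square$

The next lemma is a standard consequence of [NS] and an argument of Soulé [So].

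**Lemma 7.2.** *The kernel of $s$ is killed by $(n-1)!$, and its cokernel is torsion.*

*Proof.* We have $H^{j,i}(O)=0$ for $j>i$, by the localization sequence. So the $i$th step of the motivic filtration on $K^Q(O)$ is $i$-connective. This gives multiplicative edge maps $\varepsilon\colon H^{n,n}(O)\to K_n^Q(O)$. Up to sign, $\varepsilon s$ is the canonical map $\iota\colon K_n(O)\to K^Q_n(O)$. Rationally, $\varepsilon$ is an isomorphism onto the Adams eigenspace of weight $n$.

For a local ring with infinite residue field, Nesterenko–Suslin [NS] identify
$$\operatorname{coker}\big(H_n(GL_{n-1}(O))\to H_n(GL(O))\big)\cong K_n(O).$$
They show that the resulting map $\varphi\colon K_n^Q(O)\to K_n(O)$ satisfies $\varphi\iota=\pm(n-1)!$. This proves the first assertion.

For the second, let $z\in H^{n,n}(O)\otimes\mathbb Q$ and $y=\varepsilon z$. After subtracting a rational combination of symbols, we may assume $\varphi(y)=0$. Then the Hurewicz image of $y$ comes from $H_n(GL_{n-1}(O);\mathbb Q)$.

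The operation $\gamma^n$ is induced by a self-map of $BGL(O)^+$. This map kills the image of $H_n(GL_{n-1}(O))$, because $\gamma^n(V-(n-1))=\bigwedge^nV=0$ for the standard representation $V$ of rank $n-1$. The rational Hurewicz map of an H-space is injective, so $\gamma^ny=0$. But $\gamma^n$ acts on weight $n$ by $\pm(n-1)!$. Hence $y=0$ and $z=0$. $\square$

**Proposition 7.3.** *For every $A\in\mathcal L$ and every $n$, the map $K_n(A)\to H^{n,n}(A)$ is bijective.*

*Proof.* By Proposition 5.1 and (I5), we may assume $A=O$ and $n\ge3$.

Suppose $\ell z=s\alpha$. By Proposition 6.5, $\alpha=\ell\alpha'$ for some $\alpha'$. Then $z-s\alpha'$ is killed by $\ell$. By Lemma 7.1 it equals $s\alpha''$ with $\ell\alpha''=0$. Thus
$$z=s(\alpha'+\alpha''),\qquad\alpha=\ell(\alpha'+\alpha'').$$
The first equality shows that $\operatorname{coker}s$ is torsion-free. Taking $z=0$ shows that $\ker s$ is divisible. Both groups vanish by Lemma 7.2. $\square$

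## 8. Proofs of the main theorems

### Proof of Theorem A

Suppose first that the residue field of $A$ is not algebraic over a finite field. Then $A$ is a filtered colimit of rings in $\mathcal L$, and Proposition 7.3 applies. In particular, the theorem holds for $A(t)$ and $A(t_1,t_2)$, for every local ring $A$.

For general $A$, injectivity follows from
$$\widehat K_n(A)\subset K_n(A(t))\cong H^{n,n}(A(t)).$$

For surjectivity, continuity and Proposition 3.1(1) reduce us to $A=\mathbb Z[x_1,\dots,x_d]_{\mathfrak p}$. Let $z\in H^{n,n}(A)$. Its image in $K_n(A(t))$ lies in the equalizer $\widehat K_n(A)$. After subtracting the corresponding symbols, we may assume that $z$ vanishes over $A[t,1/g]$ for some $g$ with $\bar g$ monic.

For $i=1,2$, lift $1+t^i\bar g$ to a monic polynomial $q_i$. Then $g$ is invertible modulo $q_i$, so the transfer gives $(\deg q_i)z=0$. The two degrees are consecutive integers, so $z=0$. $\square$

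### Proof of Theorem C

(1) Geisser proved that $H^{n,n}(A;\mathbb Z/m)\to H^{n,n}(\operatorname{Frac}A;\mathbb Z/m)$ is injective for these rings [Ge, Theorem 1.2 and §4]; over a field this is classical. Combine this with Theorem A and (I3b).

(2) The map $\sigma_n$ is surjective for every local ring. Indeed, a symmetric bilinear space becomes diagonalizable after adding $\langle1\rangle$: diagonalize over the residue field, lift the basis, and orthogonalize. Hence $I(A)$ is additively generated by the forms $\langle1,-a\rangle$.

Let $A$ be as in (1), with fraction field $F$ and with more than $M_n$ elements in its residue field. By (1), (I2) and the field case [OVV, Kat], the composite
$$K_n(A)/2\to K_n(F)/2\to I^n(F)/I^{n+1}(F)$$
is injective. It factors through $\sigma_n$, so $\sigma_n$ is injective.

The source and target of $\sigma_n$ commute with filtered colimits. We may take the transition maps to be local, and then the residue fields eventually have more than $M_n$ elements. This proves (2). Unramified regular local rings are such colimits by Popescu's theorem.

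(3) Let $\mathfrak m=(x,y,z)$. The symbol $\{1+x,1+y,1+z\}$ is nonzero in $K_3(A)/2$. Indeed, $\operatorname{dlog}$ sends it to
$$dx\wedge dy\wedge dz\ne0\quad\text{in}\quad\Omega^3_{A/k}\otimes_Ak=\textstyle\bigwedge^3_k\mathfrak m.$$
We show that its Pfister form is metabolic. This is the form on functions $\{0,1\}^3\to A$ given by
$$b(v,v')=\sum_ev(e)v'(e)(1+e_1x+e_2y+e_3z).$$

Take $v_0=1$ and $v_i=e_i$ for $i=1,2,3$, and put $c_{ij}=b(v_i,v_j)$. A monomial involving at most two of the $e_i$ has sum zero in characteristic 2. Hence $c_{ii}=0$ and $c_{ij}\in\mathfrak m$.

The $v_i$ are independent modulo $\mathfrak m$, so there are $w_j$ with $b(v_i,w_j)=\delta_{ij}$. Put
$$v_i'=v_i+\sum_{j>i}c_{ij}w_j.$$
Since $\mathfrak m^2=0$, we get $b(v_i',v_i')=0$, and $b(v_i',v_j')=2c_{ij}=0$ for $i<j$. So the $v_i'$ span a totally isotropic direct summand of rank 4 in a space of rank 8. The form is therefore zero in $W(A)$. $\square$

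### Proof of Theorem B

Part (1) follows from Theorem A and (I3). Part (2) follows from part (1) and Jacobson's theorem quoted in §1, since his isomorphism composed with $\sigma_n$ is $h_n$.

For infinite residue fields, part (2) also has a proof independent of [Ja]. Write $A$ as a quotient of a localized polynomial ring over $\mathbb Z[1/2]$, and let $P$ be the henselization of that ring along the kernel. Since 2 is invertible, forms and isometries lift along $P\to A$. So $W(P)\cong W(A)$, compatibly with the powers of $I$. The map $K_n(P)\to K_n(A)$ is surjective, and $\sigma_n$ is bijective for $P$ by Theorem C(2). Hence it is bijective for $A$. $\square$
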